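\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\def\EE{\mathbb E}\def\PP{\mathbb P}\def\RR{\mathbb R}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cF{\mathcal F}\def\cW{\mathcal W}\def\eps{\varepsilon}\def\fm{\mathfrak m}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\argmin}{arg\,min}

\begin{document}
\title{Multivariate Convex Regression as a Monge--Amp\`ere Problem:\\ Exact Asymptotics in Dimensions Four and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the first-order behavior of Lipschitz convex regression in every dimension $d\ge4$, for squared error loss, for absolute error loss, and for the distributionally robust version of the latter. Uniformly over the regression function, the estimator is within $o(\sqrt{\eps_n})$ of the solution of a deterministic problem. That problem minimizes the penalized population risk minus the Monge--Amp\`ere term $\eps_n\int(\det D^2g)^{1/d}p^{1-2/d}$, where $p$ is the design density. For $d\ge5$, $\eps_n$ is a constant multiple of $n^{-2/d}$. For $d=4$ we compute $\eps_n=(\sigma/\pi)\sqrt{\log n/(12n)}$. The worst-case squared error of least squares has exact order $\eps_n$, so least squares misses the minimax rate already in dimension four. We also obtain exact limits for the training error, for the bias of smooth averages, and for the Rademacher complexity of Lipschitz convex functions.
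\end{abstract}

\section{Introduction}

Demand curves, production frontiers and option prices are often known to be convex or concave. Convex regression uses this knowledge in place of a bandwidth or a parametric model. Beyond three dimensions, the standard estimators are understood through risk bounds that agree up to logarithms but do not say what the error looks like. This paper identifies the error to first order.

We observe i.i.d.\ pairs $(X_i,Y_i)$, $1\le i\le n$, with
\begin{equation}
Y_i=f_*(X_i)+\cE_i ,
\end{equation}
where $X_i$ has density $p$ on a convex body $\Omega\subset\RR^d$ and $\cE_i$ is independent of $X_i$. Write $\|\nabla g\|_\infty$ for the supremum of the $l_\infty$-norms of the subgradients of $g$. Fix $L>0$, let $\cF$ be the set of convex $g:\RR^d\to\RR$ with $\|\nabla g\|_\infty\le L$, and consider
\begin{equation}\label{eq.est}
\widehat f_n\in\argmin_{g\in\cF}\Big\{\frac1n\sum_{i=1}^n l(Y_i,g(X_i))+\delta_n\|\nabla g\|_\infty\Big\}.
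\end{equation}
For $l(y,z)=(y-z)^2/2$ and $\delta_n=0$ this is the Lipschitz least squares estimator. For $l(y,z)=|y-z|$, Blanchet, Glynn, Yan and Zhou \cite{BGYZ} showed that the objective is the worst expected loss over a Wasserstein ball of radius $\delta_n$ around the data. They proved the rate $\widetilde O(n^{-1/d})$ for $d>4$.

Our description of \eqref{eq.est} uses the concave functional
\begin{equation}
\cA(g):=\int_\Omega\big(\det D^2g(x)\big)^{1/d}\,p(x)^{1-2/d}\,dx ,
\end{equation}
in which $D^2g(x)$ is the almost everywhere defined Hessian of the convex function $g$.

\textbf{The paper makes three contributions.}
\begin{enumerate}[leftmargin=*]
\item[i)] For $d\ge4$ we show that fitting the noise amounts to rewarding $\cA$. Uniformly in $f_*\in\cF$, the estimator is within $o_P(\sqrt{\eps_n})$ of the solution of
\begin{equation}\label{eq.det}
\inf_{g\in\cF}\big\{\EE\, l(Y,g(X))+\delta_n\|\nabla g\|_\infty-\eps_n\cA(g)\big\}
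\end{equation}
(Theorem \ref{thm.equiv}).
\item[ii)] We identify the coefficient (Theorem \ref{thm.cell}):
\begin{equation}\label{eq.eps}
\eps_n=\frac{\sigma}{\pi}\sqrt{\frac{\log n}{12\,n}}\quad(d=4),\qquad\qquad \eps_n=\kappa\,n^{-2/d}\quad(d\ge5).
\end{equation}
For squared error, $\sigma^2$ is the noise variance and $\kappa$ depends only on $d$ and the noise law. For absolute error, $\sigma=1$ and $\kappa$ depends only on $d$.
\item[iii)] We deduce that, for $\delta_n=O(\eps_n)$, the worst-case error has exact order $\sqrt{\eps_n}$, and that no fixed $f_*$ attains this order. We also find the limits of the training error, of the bias of smooth averages, and of the Rademacher complexity of $\cF$ (Theorems \ref{thm.rate} and \ref{thm.rad}).
\end{enumerate}

Two consequences stand out. First, \eqref{eq.det} explains why these estimators are suboptimal. A piecewise affine function has $\cA=0$, so the fit gains by rounding its creases, and this costs a deterministic error. In particular, the exponent $1/d$ of \cite{BGYZ} cannot be improved. Second, the failure begins in dimension four, where the worst-case squared error of least squares is of order $\sqrt{\log n/n}$ and the minimax risk is of order $n^{-1/2}$.

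Unlike \cite{BGYZ}, we assume a compactly supported design. We have no closed form for $\kappa$, and we do not determine the exact $L^2$ rate at a fixed $f_*$.

\subsection{Related Literature}

Consistency of multivariate convex least squares was proved in \cite{LG,SS}, and upper bounds on its risk in \cite{BGS,HW,Lim}. The minimax squared error over Lipschitz convex functions is of order $n^{-4/(d+4)}$ (see \cite{KGGS}). Least squares attains it for $d\le3$, where the entropy integral converges \cite{BM}. For $d=4$ the entropy bound is $n^{-1/2}\log n$, which is still the reference rate in the recent paper \cite{SB}. We know of no earlier proof that any logarithm is needed.

The closest work is that of Kur, Gao, Guntuboyina and Sen \cite{KGGS}. For $d\ge5$ they prove the lower bound $n^{-2/d}(\log n)^{-4(d+1)/d}$ for least squares at a piecewise affine approximation of a quadratic. We use their example. They leave the mechanism open and suggest that the fit is drawn towards the quadratic. Kur, Putterman and Rakhlin \cite{KPR} show that suboptimality of least squares must come from bias, and \eqref{eq.det} identifies that bias. Our use of nets and concentration to make the large scales deterministic is in the spirit of their argument and of Chatterjee's variational view of least squares \cite{Cha}. A different, polynomial-time estimator that is minimax up to logarithms is given in \cite{KP}.

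The proofs also draw on random geometry and homogenization. Defining a constant by a superadditive cell problem goes back to \cite{BHH,DM}. Dimension four resembles the planar matching problem, where the order $\sqrt{\log n/n}$ and a multiscale lower bound are due to \cite{AKT}, and the constant for quadratic cost to \cite{AST}. Scale-by-scale recursions for an effective coefficient appear in critical homogenization problems such as \cite{ABK}. Here affine invariance reduces a nonlinear recursion to a scalar one. We also use a Calder\'on--Zygmund truncation \cite{Stein}, with its level chosen by pigeonholing as in \cite{DMS}.

\subsection{Organization}

Section \ref{sec.cell} solves the cell problem that defines $\eps_n$. Section \ref{sec.det} constructs the deterministic equivalent, and Section \ref{sec.rate} gives rates and limits. Appendix A proves Theorems \ref{thm.equiv}--\ref{thm.rad}, and Appendix B proves the lemmas.

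\section{Main Results}

Throughout, $d\ge4$. Constants $C,c>0$ depend only on the fixed data of the problem, never on $n$ or $f_*$. For $A\succeq0$ put $\Phi(A):=(\det A)^{1/d}$, which is concave and increasing, and let $|A|$ be the Frobenius norm. Inequalities such as $D^2w\succeq-A$ are meant in the sense of distributions. For convex $g$, $\Delta g(E)$ is the mass that the measure $\Delta g$ gives to $E$. Let $Q_0:=(-\frac12,\frac12)^d$, and let $\lambda Q$ be the dilate of a cube $Q$ about its center. Fix a smooth even probability density $\varphi$ with compact support in $Q_0$, and put $\varphi_r:=r^{-d}\varphi(\cdot/r)$.

\subsection{The Cell Problem}\label{sec.cell}

Let $\xi$ be centered and sub-Gaussian with variance $\sigma^2>0$. Let $\Pi$ be a Poisson process of intensity $m\ge1$ on $\RR^d$ whose points carry independent marks distributed as $\xi$. Put $Z_m(w):=m^{-1}\sum_{(x,\xi)\in\Pi}\xi\,w(x)$. For an open set $D$ and $A\succ0$, let $\cW(D,A)$ be the set of continuous $w$ with compact support in $D$ and $D^2w\succeq-A$. Define
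\[
k(m):=m^{2/d}\,\EE\sup_{w\in\cW(Q_0,I)}Z_m(w).
\]
This measures how much noise can be fitted by changing $|x|^2/2$ inside a cube while keeping it convex.

Call $D$ an \emph{$A$-cube} if $A^{1/2}D$ is an open cube. An affine change of variables gives, for every $A$-cube,
\begin{equation}\label{eq.scale}
\EE\sup_{w\in\cW(D,A)}Z_m(w)=m^{-2/d}\,k(m|D|)\,\Phi(A)\,|D|.
\end{equation}
Perturbations with disjoint supports can be added. Packing $Q_0$ with cubes of volume $m/m'$ therefore gives
\begin{equation}\label{eq.super}
k(m')\ge\big(1-d(m/m')^{1/d}\big)k(m)\qquad(m'\ge m).
\end{equation}

\begin{theorem}[Cell asymptotics]\label{thm.cell}
If $d\ge5$, then $k(m)\to\kappa\in(0,\infty)$ as $m\to\infty$. If $d=4$, then
\[
k(m)\sim\frac\sigma\pi\sqrt{\frac{\log m}{6}}.
\]
\end{theorem}

In both cases \eqref{eq.eps} reads $\eps_n\sim n^{-2/d}k(\sqrt n)$.

\begin{proof}[Proof of Theorem \ref{thm.cell}]
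Chaining (fact (F4) in Appendix A) gives $k(m)\le C$ for $d\ge5$ and $k(m)\le C\log(2m)$ for $d=4$. Also $k>0$, since $\cW(Q_0,I)$ contains a bump and its negative. For $d\ge5$, \eqref{eq.super} shows that $k(m)\to\sup k$.

Let $d=4$ and, by homogeneity, $\sigma=1$. We use two one-step estimates, proved in Appendix B. In each, $\tau\in(0,1)$ is arbitrary and $C_\tau$ is a large enough constant.

\begin{lemma}\label{lem.up}
Let $M\ge C_\tau$ be a power of two and $m\ge M^{40}$. Suppose that
\[
K\ge k\big(mM^{-4}\log^{32}m\big),\qquad K\ge C_\tau\Big(\sup_{1\le m'\le M^{40}}k(m')+\sqrt{\log M}+\log\log m\Big).
\]
Then $k(m)\le K+(1+\tau)\dfrac{\log M}{3\pi^2K}+C_\tau\log\log m$.
\end{lemma}

\begin{lemma}\label{lem.low}
Let $C_\tau\le\Lambda\le M$ be integers, $m_0\ge1$, $0\le K\le k(m_0)$ and $0<\beta\le1/(C_\tau\log M)$. Then
\[
k(m_0M^4\Lambda^8)\ge K+\Big[(1-\tau)\beta-(1+\tau)\tfrac3{32}K\beta^2\Big]\frac{\log M}{8\pi^2}-C_\tau\frac{K+1}\Lambda .
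\]
\end{lemma}

\emph{Upper bound.} Write $t=\log m$ and $t'=t-4\log M+32\log t$. We first show $k(e^t)\le B(1+t)^{3/5}$ by induction over unit intervals of $t$. For large $B$, the chaining bound covers as long an initial range as we wish. Beyond it, apply Lemma \ref{lem.up} with $\tau=\frac12$, $\log M\in[t^{3/5},2t^{3/5}]$ and $K=B(1+t')^{3/5}$. The second hypothesis holds by the chaining bound, and we get $k(e^t)\le K+C\log t$. This closes the induction because $(1+t)^{3/5}-(1+t')^{3/5}\ge ct^{1/5}$.

Now fix $\tau$ and $c_1>(1+\tau)/(6\pi^2)$, and take $\log M\in[t^{2/3},2t^{2/3}]$. The supremum in Lemma \ref{lem.up} is $O(t^{2/5})$, so for large $t$ the second hypothesis holds whenever $K\ge\sqrt{c_1t'}$. For large $t$ we also have
\[
\sqrt{c_1t}-\sqrt{c_1t'}=(2+o(1))\sqrt{c_1/t}\,\log M\ \ge\ (1+\tau)\frac{\log M}{3\pi^2\sqrt{c_1t'}}+C_\tau\log t .
\]
Induction gives $k(e^t)\le\sqrt{c_1t}+B'$ for some $B'$. Hence $\limsup k(m)^2/\log m\le1/(6\pi^2)$.

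\emph{Lower bound.} In Lemma \ref{lem.low} take $\tau=\frac12$, $\beta=1/(C_\tau\log M)$ and $\Lambda=M\to\infty$. This gives $\sup k\ge k(m_0)+c$ for every $m_0$, so $k$ is unbounded. Now fix a small $\tau$, start from a large value $K_0=k(m_0)$, and define
\[
M_i=\lceil e^{\sqrt{K_i}}\rceil,\quad \Lambda_i=\lceil K_i^2\rceil,\quad m_{i+1}=m_iM_i^4\Lambda_i^8,\quad K_{i+1}=K_i+(1-4\tau)\frac{\log M_i}{3\pi^2K_i}.
\]
Lemma \ref{lem.low} with $\beta=16/(3K_i)$ shows inductively that $K_i\le k(m_i)$. If $K_0$ is large enough, then
\[
K_{i+1}^2-K_i^2\ge\frac{1-5\tau}{6\pi^2}(\log m_{i+1}-\log m_i).
\]
Moreover $m_{i+1}/m_i\to\infty$, while $\log m_{i+1}\sim\log m_i$ because $K_i\le C\log(2m_i)$. For $m_{i+1}\le m<m_{i+2}$, \eqref{eq.super} gives $k(m)\ge(1-o(1))K_i$. Thus $\liminf k(m)^2/\log m\ge(1-5\tau)/(6\pi^2)$.
\end{proof}

\subsection{Construction of the Deterministic Equivalent}\label{sec.det}

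\begin{assumption}\label{as.X}
The density $p$ is continuous and strictly positive on the compact convex body $\Omega$. The function $f_*$ belongs to $\cF$ and may depend on $n$.
\end{assumption}

\begin{assumption}\label{as.E}
One of the following holds.
\begin{enumerate}[label=(\roman*),nosep]
\item $l(y,z)=(y-z)^2/2$, and $\cE$ is centered, sub-Gaussian and nondegenerate. Put $\xi=\cE$.
\item $l(y,z)=|y-z|$, and $\cE$ has median zero and a continuous positive density near zero. Put $\xi=\operatorname{sign}\cE$.
\end{enumerate}
\end{assumption}

\begin{assumption}\label{as.d}
For some fixed $a\ge1$ and all large $n$, $0\le\delta_n\le n^{-2/d}(\log n)^a$.
\end{assumption}

Define $\eps_n$ by \eqref{eq.eps} for this $\xi$, and let $\|\cdot\|$ be the norm of $L^2(p)$. Put
\[
R_n(g):=\frac1n\sum_{i=1}^n\big[l(Y_i,g(X_i))-l(Y_i,f_*(X_i))\big],\qquad R(g):=\EE R_n(g).
\]
The empirical and deterministic objectives are
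\[
\widehat J_n(g):=R_n(g)+\delta_n\|\nabla g\|_\infty,\qquad J_n(g):=R(g)+\delta_n\|\nabla g\|_\infty-\eps_n\cA(g).
\]
Both are convex. Let $\bar f_n$ be any element of $\cF$ with $J_n(\bar f_n)\le\inf_\cF J_n+\eps_n^2$. It does not depend on the data.

\begin{theorem}[Deterministic equivalent]\label{thm.equiv}
Under Assumptions \ref{as.X}--\ref{as.d}, every solution of \eqref{eq.est} satisfies
\[
\widehat J_n(\widehat f_n)=\inf_\cF J_n+o_P(\eps_n),\qquad\quad\|\widehat f_n-\bar f_n\|^2=o_P(\eps_n).
\]
\end{theorem}

\begin{remark}
The estimator of \cite{BGYZ} has the cap $\log n$ in place of $L$, and a radius with $\delta_n/\eps_n\to\infty$ that satisfies Assumption \ref{as.d}. It is covered by taking $L\ge1+2\sup_n\|\nabla f_*\|_\infty$. Indeed, Theorem \ref{thm.equiv} with radius zero gives $\min_\cF R_n=O_P(\eps_n)$, so all solutions of \eqref{eq.est} have $\|\nabla\widehat f_n\|_\infty\le L/2+o_P(1)$. By convexity, raising an inactive cap does not change the set of solutions.
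\end{remark}

\subsection{Rate of Convergence}\label{sec.rate}

As in \cite{BGYZ}, write $l_1(f,g):=n^{-1}\sum_i|f(X_i)-g(X_i)|$.

\begin{theorem}\label{thm.rate}
Let Assumptions \ref{as.X}--\ref{as.d} hold.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item For every sequence of regression functions, $\|\widehat f_n-f_*\|^2=O_P(\eps_n+\delta_n)$. There are $c>0$ and a sequence of regression functions, piecewise affine on $\Omega$ and not depending on $\delta_n$, for which
\[
\PP\Big(\min\big\{\|\widehat f_n-f_*\|,\ l_1(\widehat f_n,f_*)\big\}\ge c\sqrt{\eps_n}\Big)\to1 .
\]
\item If $f_*\in\cF$ is fixed and $\delta_n=O(\eps_n)$, then $\|\widehat f_n-f_*\|^2=o_P(\eps_n)$. If $\delta_n=0$, then also $R_n(\widehat f_n)/\eps_n\to-\cA(f_*)$ in probability.
\item Take squared error loss and $\delta_n=0$. Let $f_*$ be fixed and $C^2$ on $\Omega$, with $H:=D^2f_*\succ0$ on $\Omega$ and $\|\nabla f_*\|_\infty<L$. For every $\psi\in C^2(\RR^d)$, in probability,
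\[
\frac1{n\eps_n}\sum_{i=1}^n\psi(X_i)\big(\widehat f_n-f_*\big)(X_i)\ \to\ \frac1d\int_\Omega\Phi(H)\tr(H^{-1}D^2\psi)\,p^{1-2/d}\,dx .
\]
\end{enumerate}
\end{theorem}

Since $\sqrt n\,\eps_n\to\infty$, part (c) shows that smooth averages of the fitted values are in general not root-$n$ consistent for any $d\ge4$.

\begin{theorem}\label{thm.rad}
Let $p$ be as in Assumption \ref{as.X}, and let $\xi_i$ be independent copies of $\xi$, independent of the design. Then
\[
\EE\sup_{g\in\cF,\ g(0)=0}\ \frac1n\sum_{i=1}^n\xi_ig(X_i)\ \sim\ 2L\Big(\int_\Omega p^{\frac{d-2}{d-1}}\Big)^{\frac{d-1}d}n^{-2/d}k(n).
\]
\end{theorem}

For Rademacher signs and the uniform design on $[0,1]^4$, the right side is asymptotic to $(2L/\pi)\sqrt{\log n/(6n)}$.

\section*{Appendix A. Proofs of Theorems \ref{thm.equiv}, \ref{thm.rate} and \ref{thm.rad}.}

Write $S_n(u):=n^{-1}\sum_i\xi_iu(X_i)$. Let $\|\cdot\|_+$ be the supremum norm on a fixed cube that contains $\Omega$ in its interior. All our function classes are separable. A ``maximizer'' of a random functional means a measurable choice whose loss is arbitrarily small. We use five standard facts.

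\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item \emph{Convex functions.} If $g$ is convex on $4Q_0$, its supremum norm and Lipschitz constant on $3Q_0$ are at most $C\int_{4Q_0}|g|$. By Poincar\'e's inequality, this integral is at most $C\Delta g(4Q_0)$ after an affine function is subtracted. If $g\in\cF$, then $\Delta g$ has bounded mass on any fixed bounded set, and $\int_{\RR^d}\det D^2g\le(2L)^d$. Hence
\begin{equation}\label{eq.small}
\int_E\Phi(D^2g)\le2L|E|^{1-1/d}.
\end{equation}
A Lipschitz convex function on $\Omega$ extends to $\RR^d$ with the same gradient bound, as the supremum of its tangent planes at interior points. We call this its minimal extension.

\item \emph{Entropy} \cite{Bro}. A uniformly bounded and uniformly Lipschitz class of convex functions on a cube has an $\eta$-net in supremum norm of size $\exp(C\eta^{-d/2})$.

\item \emph{Concentration.} Let $U=\sup_u\{Z_m(u)-c_u\}$, where the $c_u$ are constants and the functions $u$ are bounded by $\eta$ and supported in a fixed bounded set. Then
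\[
\EE e^{\lambda(U-\EE U)}\le e^{C\lambda^2\eta^2/m}\qquad(|\lambda|\le m/\eta).
\]
To see this, split $\Pi$ into $\lceil m\rceil$ i.i.d.\ processes. The $j$th Doob martingale difference is at most $\eta(V_j+\EE V_j)/m$ in size, where $V_j$ is the sum of the absolute marks of the $j$th process in the set. So the maximum of $e^H$ such centered variables, $1\le H\le Cm$, has mean at most $C\eta\sqrt{H/m}$. The same holds for $S_n$.

\item \emph{Chaining.} For a class as in (F2) and $m^{-2/d}\le\eta\le t\le1$, facts (F2) and (F3) bound the expected maximal increment of $Z_m$ or $S_m$ between an $\eta$-net and a $t$-net by
\[
Cm^{-1/2}\log(2t/\eta)\quad(d=4),\qquad\quad Cm^{-1/2}\eta^{1-d/4}\quad(d\ge5).
\]
Taking $\eta=m^{-2/d}$ bounds the expected supremum over the class. Similarly, suppose $\rho(e,0)=0$ and $\rho(e,\cdot)$ is $\lambda(e)$-Lipschitz on the range of $g-f_*$. Symmetrization and chaining bound the expected supremum of the centered empirical mean of $\rho(\cE,(g-f_*)(X))$ by $C(\EE\lambda(\cE)^2)^{1/2}n^{-2/d}\log n$.

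\item \emph{Changing the point process.} Replacing the sample by a Poisson process of intensity $np$ changes an expected supremum of $S_n$, over functions bounded by $\eta$, by at most $C\eta n^{-1/2}$. By Jensen's inequality, adding independent points with centered marks cannot decrease an expected supremum.
\end{enumerate}

Concavity gives $\Phi(D^2(g*\varphi_r))\ge\Phi(D^2g)*\varphi_r$. Moving the mollifier onto $p^{1-2/d}1_\Omega$ and using the $L^d$ bound in (F1), we get
\begin{equation}\label{eq.moll}
\cA(g)\le\cA(g*\varphi_r)+o(1)\quad\text{as }r\to0,\text{ uniformly on }\cF .
\end{equation}

The next lemma computes the amount of noise that can be fitted near a given convex function. It is proved in Appendix B.

\begin{lemma}\label{lem.width}
Let $\Lambda=\log n$, let $r=r_n\to0$ with $nr^d\ge n^{1/3}$, and put $\eps=n^{-2/d}k(nr^d)$. For $G\in\cF$ let
\[
\cB(G):=\{g\in\cF:\ \|\nabla g\|_\infty\le\|\nabla G\|_\infty,\ \|g-G\|_+\le\Lambda^2r^2\}.
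\]
If $\Lambda r\le1$, the following hold uniformly in $G\in\cF$.
\begin{enumerate}[label=(\alph*),nosep]
\item For some $G'\in\cB(G)$, $\ \EE\sup\{S_n(g-G):g\in\cF,\ \|g-G\|_+\le r^2/\Lambda^2\}\le\eps(\cA(G')+o(1))$.
\item $\EE\sup_{g\in\cB(G)}S_n(g-G)\ge\eps(\cA(G)-o(1))$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm.equiv}]
1. \emph{Localization.} We have $R(g)=\int T(g-f_*)p$, where $T$ is convex, $T(0)=0$, $|T'(s)|\le C|s|$, and $T''\ge c$ near zero. Put $t_n=n^{-1/d}(\log n)^{a+1}$ and
\[
\cF_0=\{g\in\cF:\sup_\Omega|g-f_*|\le1\},\qquad\cF_1=\{g\in\cF:\|g-f_*\|\le t_n\}.
\]
By the Lipschitz bound, $\sup_\Omega|g-f_*|\le s_n:=Ct_n^{2/(d+2)}$ on $\cF_1$.

Let $g$ be the last point of $\cF_0$ on the segment from $f_*$ to $\widehat f_n$. Convexity gives $\widehat J_n(g)\le\widehat J_n(f_*)\le L\delta_n$. By (F4),
\[
c\|g-f_*\|^2\le R(g)\le L\delta_n+O_P(n^{-2/d}\log n).
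\]
So, with probability tending to one, $\sup_\Omega|g-f_*|<1$, $g=\widehat f_n$ and $\|\widehat f_n-f_*\|\le t_n/2$. Since $R(\bar f_n)\le L\delta_n+C\eps_n$, the same argument gives
\begin{equation}\label{eq.bar}
\|\bar f_n-f_*\|^2\le C(\delta_n+\eps_n)\le t_n^2/4 .
\end{equation}

2. \emph{Linearization.} Write $l(\cE,s)-l(\cE,0)=-\xi s+\rho(\cE,s)$. On $|s|\le s_n$, the Lipschitz constant of $\rho(e,\cdot)$ is at most $s_n$ for squared error and at most $2\cdot1\{|e|\le s_n\}$ for absolute error. Since $s_n$ is polynomially small, (F4) gives
\begin{equation}\label{eq.lin}
\sup_{g\in\cF_1}\big|R_n(g)-R(g)+S_n(g-f_*)\big|=o_P(\eps_n).
\end{equation}
We apply Lemma \ref{lem.width} with $r=n^{-1/(2d)}(\log n)^{-a-2}$, for which $\eps\sim\eps_n$. Changing $g\in\cF_1$ by at most $2\Lambda^2r^2$ in supremum norm changes $R(g)$ by at most $Ct_n\Lambda^2r^2=o(\eps_n)$.

3. \emph{Lower bound on $\widehat J_n$.} Put $\eta=r^2/\Lambda^2$. Partition $\cF_1$ into $\exp(C\eta^{-d/2})$ sets of $\|\cdot\|_+$-diameter at most $\eta$. In each set choose a representative $G$ that minimizes $\|\nabla G\|_\infty$ to within $1/n$.

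We claim that $\max_G|S_n(G-f_*)|=o_P(\eps_n)$. On a $t_n$-net of $\cF_1$, Bernstein's inequality bounds the expected maximum by $C(t_n^{1-d/4}n^{-1/2}+t_n^{-d/2}/n)$. By (F4), passing to the representatives adds $O(n^{-1/2}\log\log n)$ if $d=4$ and $\widetilde O(n^{-1/d-1/4})$ if $d\ge5$. All these terms are $o(\eps_n)$.

By (F3), the suprema in Lemma \ref{lem.width}(a) exceed their means by $O_P(\eta^{1-d/4}n^{-1/2})=o_P(\eps_n)$, simultaneously for all representatives. Let $G$ represent the set containing $\widehat f_n$. Then $S_n(\widehat f_n-f_*)\le\eps_n\cA(G')+o_P(\eps_n)$, and \eqref{eq.lin} gives
\begin{equation}\label{eq.lowJ}
\widehat J_n(\widehat f_n)\ge J_n(G')-o_P(\eps_n),\qquad\|\widehat f_n-G'\|_+\le2\Lambda^2r^2=o(\sqrt{\eps_n}).
\end{equation}

4. \emph{Upper bound on $\widehat J_n$.} By Lemma \ref{lem.width}(b) and (F3), some random $g\in\cB(\bar f_n)\subset\cF_1$ has $S_n(g-\bar f_n)\ge\eps_n\cA(\bar f_n)-o_P(\eps_n)$. Also $S_n(\bar f_n-f_*)=O_P(t_nn^{-1/2})$. By \eqref{eq.lin},
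\[
\widehat J_n(\widehat f_n)\le\widehat J_n(g)\le J_n(\bar f_n)+o_P(\eps_n).
\]
With \eqref{eq.lowJ}, this proves the first assertion and shows that $J_n(G')\le\inf J_n+o_P(\eps_n)$. Both $G'$ and $\bar f_n$ are uniformly close to $f_*$ on $\Omega$, so
\[
c\|G'-\bar f_n\|^2\le J_n(G')+J_n(\bar f_n)-2J_n\big((G'+\bar f_n)/2\big)\le o_P(\eps_n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.rate}]
(a) The upper bound follows from \eqref{eq.bar} and Theorem \ref{thm.equiv}.

For the lower bound, let $\ell=\theta\eps_n^{1/4}$, and let $q$ be the piecewise linear interpolant of $s^2$ on $\ell\mathbb Z$. Let $f_0$ and $f_*$ be the minimal extensions from $\Omega$ of $c_0|x|^2$ and $c_0\sum_jq(x_j)$, with $c_0$ so small that both lie in $\cF$. Then $R(f_0)\le C\theta^4\eps_n$. Since $\sup_\Omega|\bar f_n-f_0|$ is polynomially small, difference quotients give $\|\nabla\bar f_n\|_\infty\ge\|\nabla f_0\|_\infty-n^{-c}$. Comparing $J_n(\bar f_n)$ with $J_n(f_0)$ now yields
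\[
\cA(\bar f_n)\ge\cA(f_0)-C\theta^4-o(1)\ge\cA(f_0)/2
\]
for a small fixed $\theta$.

On each grid cube $Q\subset\Omega$ of side $\ell$ the function $f_*$ is affine. Testing against a cutoff gives
\[
\Delta\bar f_n((1-s)Q)\le C(s\ell)^{-2}\int_Q|\bar f_n-f_*|\qquad(0<s<1).
\]
Use $\Phi\le\tr$ on the cubes $(1-s)Q$ and \eqref{eq.small} on the rest of $\Omega$. Then
\[
\cA(\bar f_n)\le C(s+\ell)^{1-1/d}+C(s\ell)^{-2}\int_\Omega|\bar f_n-f_*|\,p .
\]
A small fixed $s$ gives $\int|\bar f_n-f_*|p\ge c\sqrt{\eps_n}$. Theorem \ref{thm.equiv} transfers this to $\widehat f_n$, and (F4) with $\rho(e,s)=|s|$ transfers it to $l_1$.

(b) We may take $f_*$ to be its own minimal extension. Every subsequence of $\bar f_n$ has a further subsequence that converges locally uniformly to some $f\in\cF$ with $f=f_*$ on $\Omega$. Along it, $\liminf\|\nabla\bar f_n\|_\infty\ge\|\nabla f_*\|_\infty$, and \eqref{eq.moll} gives
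\[
\limsup_n\cA(\bar f_n)\le\lim_{r\to0}\cA(f*\varphi_r)=\cA(f_*).
\]
The equality holds because $\Phi(D^2(f*\varphi_r))$ converges almost everywhere and is bounded in $L^d$. Now $J_n(\bar f_n)\le J_n(f_*)+\eps_n^2$ forces $R(\bar f_n)=o(\eps_n)$ and $\inf J_n=J_n(f_*)+o(\eps_n)$. Apply Theorem \ref{thm.equiv}.

(c) Let
\[
V_n(s)=\min_{g\in\cF}\frac1{2n}\sum_i\big[(Y_i+s\psi(X_i)-g(X_i))^2-\cE_i^2\big].
\]
Up to constants this is a squared distance to a closed convex set. It is therefore convex and differentiable, with
\[
V_n'(0)=S_n(\psi)-\frac1n\sum_i\psi(X_i)(\widehat f_n-f_*)(X_i).
\]
For small $|s|$, part (b) applies to $f_*+s\psi$ and gives $V_n(s)/\eps_n\to-\cA(f_*+s\psi)$ in probability. The limit is differentiable at zero, so by convexity the derivatives at zero converge. Finally, $S_n(\psi)=O_P(n^{-1/2})=o_P(\eps_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.rad}]
Apply Lemma \ref{lem.width} with $r=1/\log n$, so that $\eps\sim n^{-2/d}k(n)$. Take a $(\log n)^{-4}$-net of the class. By (F3) and (F4), the maximum of $S_n$ on the net and the fluctuations of the local suprema contribute $o(\eps)$. So does a bounded additive constant in $g$. The two parts of the lemma then show that the expected supremum is $\eps(\sup_\cF\cA+o(1))$.

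H\"older's inequality and (F1) give $\cA(g)\le2L(\int p^{(d-2)/(d-1)})^{(d-1)/d}$. Let $q$ be the probability density proportional to $p^{(d-2)/(d-1)}$. By Brenier's theorem \cite{Bre}, the gradient of some convex $g$ pushes $q$ to the uniform law on $[-L,L]^d$. By \cite{McC}, $\det D^2g=(2L)^dq$ almost everywhere on $\Omega$. The minimal extension of $g$ attains equality.
\end{proof}

\section*{Appendix B. Proofs of Lemmas.}

We begin with the estimate that produces the determinant. Lemmas \ref{lem.up} and \ref{lem.low} come next. Lemma \ref{lem.width}, which uses Theorem \ref{thm.cell}, comes last.

\begin{lemma}\label{lem.avg}
Let $G$ be convex on $4Q_0$ with $\Delta G(4Q_0)\le1$, and let $m\ge1$ and $0<h\le c$. Then
\[
\EE\sup_gZ_m\big(\varphi\,(g-G)\big)\le m^{-2/d}k(mh^{-2d})\Big[\Phi\big(D^2(G*\varphi)(0)\big)+Ch^{1/d}\Big],
\]
where the supremum is over convex $g$ with $|g-G|\le h^2$ on $3Q_0$.
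\end{lemma}

\begin{proof}
Compare the derivatives of $g$ and $G$ with their one-sided difference quotients. For each coordinate vector $e_j$ and almost every $x\in Q_0$,
\[
|\partial_j(g-G)(x)|\le b_j(x):=\frac{G(x+he_j)+G(x-he_j)-2G(x)+2h^2}h,\qquad\int_{Q_0}b_j\le3h .
\]
By the product rule, every $w=\varphi(g-G)$ satisfies $D^2w\succeq-\mu$, where
\[
\mu:=\varphi\,D^2G+C\Big(h^2+\sum_jb_j\Big)1_{Q_0}\,I\,dx .
\]
This positive semidefinite measure does not depend on $g$. Its total mass is at most $A:=D^2(G*\varphi)(0)+C'hI$, whose condition number is at most $C/h$.

Let $D'$ be an $A$-cube of volume $h^{-2d}$ with edges along eigenvectors of $A$. Its edges have length at least $ch^{-3/2}$. So there is a box $D$ with $\overline{D+Q_0}\subset D'$ and $|D'|\le(1+Ch)|D|$.

Let $w(\cdot\,;\Pi)$ be a maximizer, and average its translates, each computed in the translated environment:
\[
\bar w(x):=\int_Dw(x-z;\Pi-z)\,dz .
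\]
Then $D^2\bar w\succeq-\mu*1_D\succeq-A$, so $\bar w\in\cW(D',A)$. Stationarity of $\Pi$ gives $\EE Z_m(\bar w)=|D|\,\EE Z_m(w)$. By \eqref{eq.scale},
\[
\EE Z_m(w)\le(1+Ch)\,m^{-2/d}k(mh^{-2d})\,\Phi(A).
\]
Finally, $\Phi$ is H\"older continuous with exponent $1/d$ on bounded sets.
\end{proof}

\paragraph{Preliminaries for $d=4$.} In the next two proofs $d=4$, $\sigma=1$ and $N_m:=\sqrt m\,Z_m$. Thus $\EE|N_m(u)|^2=\int|u|^2$ and $k(m)=\EE\sup_{\cW(Q_0,I)}N_m$. We identify $Q_0$ with the torus, write $\|\cdot\|_2$ for its $L^2$ norm, and put $\mathbf e_j(x)=e^{2\pi i\langle j,x\rangle}$. Note that
\begin{equation}\label{eq.V}
V:=\sum_{j\in\mathbb Z^4,\ 0<|j|\le M}(2\pi|j|)^{-4}=\frac{\log M}{8\pi^2}+O(1).
\end{equation}

For $A\succeq0$ define
\[
e(A):=\frac{3\tr A+\det A+3}{16}-\Phi(A).
\]
We have $16e=3(\tr A-4\Phi)+(\Phi^4-4\Phi+3)$. Both brackets are nonnegative, and both vanish only at $A=I$. Also $e(A)\ge\frac3{16}\tr A-C$. Together with Taylor expansion, this gives
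\begin{equation}\label{eq.e}
e(I+B)=\tfrac3{32}|B|^2+O(|B|^3),\qquad e(I+B)\ge c\min(|B|^2,|B|).
\end{equation}
If $v$ is smooth and periodic, then $\int\tr(I+D^2v)=4$ and $\int\det(I+D^2v)=1$. Hence, when $D^2v\succeq-I$,
\begin{equation}\label{eq.D}
\cD(v):=\int e(I+D^2v)=1-\int\Phi(I+D^2v)\in[0,1].
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem.up}]
Put $r=1/M$, $h=(\log m)^{-4}$, $m'=mr^4$ and $k'=k(m'h^{-8})$. Then $k'\le K$ and $k'\le C\log m$.

1. \emph{A pathwise local bound.} Define
\[
\zeta:=\sup_g\Big\{N_{m'}\big(\varphi\,(g-g*\varphi*\varphi)\big)-k'\,\Phi\big(D^2(g*\varphi)(0)\big)\Big\}\ \ge0,
\]
the supremum being over convex $g$ with $\Delta g(4Q_0)\le1$. Affine functions do not affect the expression. By (F1) we may therefore assume that the class is uniformly bounded and Lipschitz on $3Q_0$.

Let $G$ be the nearest point to $g$ in an $h^2$-net of the class. Split the noise term as
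\[
N_{m'}(\varphi(g-G))+N_{m'}(\varphi G)-N_{m'}\big(\varphi\,(g*\varphi*\varphi)\big).
\]
By Lemma \ref{lem.avg}, (F2) and (F3), the first term exceeds $k'\Phi(D^2(g*\varphi)(0))$, uniformly in $g$, by at most a variable of mean $C+Ck'h^{1/4}\le C$. The supremum of the second term has mean at most $C\log(1/h)$, by (F4). The third is bounded by $C\int_{3Q_0}|N_{m'}(\varphi\,(\varphi*\varphi)(\cdot-y))|\,dy$, whose mean is at most $C$. Using (F3) once more, we obtain
\begin{equation}\label{eq.zeta}
\EE\zeta\le C\log\log m,\qquad\EE(\zeta-\zeta_0)_+\le M^{-4},\qquad\zeta_0:=C\big(\log\log m+\sqrt{\log M}\big).
\end{equation}

2. \emph{Scales below $r$.} Extend $w\in\cW(Q_0,I)$ periodically, and put $g=w+|x|^2/2$ and $v=w*\varphi_r$. The functions $w-v*\varphi_r$ and $g-g*\varphi_r*\varphi_r$ differ by a bounded constant.

Insert $1=\int\varphi_r(\cdot-x)\,dx$. For each $x$, apply Step 1 to $r^{-2}g(x+r\,\cdot)$ divided by $\fm(x):=r^{-4}\Delta g(x+4rQ_0)$. This gives
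\[
N_m(w-v*\varphi_r)\le C|N_m(1)|+k'\int\Phi(I+D^2v)+\int\zeta_x\,\fm(x)\,dx ,
\]
where each $\zeta_x$ is distributed as $\zeta$ and does not depend on $w$. We have $\fm\le4M^4$, and
\[
\fm(x)\le r^{-4}\int_{x+5rQ_0}\tr(I+D^2v)\le C+Cr^{-4}\int_{x+5rQ_0}e(I+D^2v).
\]
Therefore $\int\zeta_x\fm\le C\int\zeta_x+C\zeta_0\cD(v)+4M^4\int(\zeta_x-\zeta_0)_+$. By \eqref{eq.D} and \eqref{eq.zeta},
\begin{equation}\label{eq.macro}
k(m)\le K+C\log\log m+\EE\sup_v\big\{N_m(v*\varphi_r)-(K-C\zeta_0)\cD(v)\big\}.
\end{equation}
Here $v$ ranges over smooth periodic functions with $D^2v\succeq-I$ and $|v|+|\nabla v|\le C$.

3. \emph{Lowering the intensity.} In \eqref{eq.macro} we may replace $N_m$ by $N:=N_{m_1}$, where $m_1=M^{40}$, at a cost of at most $C$. Indeed, frequencies $|j|>M^2$ contribute at most $C$ in mean, by the decay of $\widehat\varphi$. Without them, the supremum is a $C$-Lipschitz function of $n_0\le CM^8$ real Fourier coefficients of the noise, whose covariance is the identity.

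Gaussian smoothing at scale $n_0^{-1/2}$ changes this function by at most $C$ and makes its third directional derivatives at most $Cn_0$. By Lindeberg's replacement argument, for any intensity at least $m_1$, the mean of the smoothed function is within $Cn_0^{5/2}m_1^{-1/2}\le C$ of its Gaussian value.

4. \emph{Truncation.} Fix a small $\theta>0$ depending on $\tau$. We claim that $v=v_0+\sum_Qv_Q$, for disjoint dyadic cubes $Q$ of side at most $1/16$, where $v_Q$ is supported in $2Q$, $|v_0|\le C$, and
\begin{equation}\label{eq.cz}
D^2v_Q\succeq-C1_{2Q}I,\qquad\sum_Q|Q|\le C_\theta\cD(v),\qquad\|D^2v_0\|_2^2\le\tfrac{32}3(1+C\theta)\cD(v).
\end{equation}
If $\cD(v)$ exceeds a small constant $c_\theta$, take $v_0=0$ and use a fixed partition of unity.

Otherwise put $B=D^2v$. Let $\lambda_i=2^{-i}\theta$ for $1\le i\le\lceil1/\theta\rceil$, and let $O_i$ be the set where the Hardy--Littlewood maximal function of $|B|$ exceeds $\lambda_i$. The weak type inequality and \eqref{eq.e} give
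\[
\sum_i\lambda_i^2|O_i|\le C\sum_i\lambda_i\int_{|B|>\lambda_i/2}|B|\le C\int\min(|B|^2,|B|)\le C\cD(v).
\]
So some pair $(\lambda,O)=(\lambda_i,O_i)$ has $\lambda^2|O|\le C\theta\cD(v)$. In particular $|O|$ is small.

Take a Whitney decomposition of $O$ into dyadic cubes $Q$ of side $s_Q$, with a smooth partition of unity $\chi_Q$ supported in the cubes $2Q\subset O$. These have bounded overlap, and overlapping ones have comparable sides. A bounded dilate of $Q$ meets the complement of $O$, so the mean of $|B|$ over it is at most $C\lambda$. By Poincar\'e's inequality, the mean of $|v-\ell_Q|$ over that dilate is at most $C\lambda s_Q^2$ for some affine $\ell_Q$.

Since $v+|x|^2/2$ is convex, (F1) gives $|v-\ell_Q|\le Cs_Q^2$ and $|\nabla(v-\ell_Q)|\le Cs_Q$ on $2Q$. Hence $v_Q:=\chi_Q(v-\ell_Q)$ satisfies the first bound in \eqref{eq.cz}, and $\sum v_Q$ converges uniformly and in $W^{2,1}$. Put $v_0=v-\sum v_Q$. Almost everywhere off $O$ we have $D^2v_0=B$ and $|B|\le\lambda$. On $O$ we have $v_0=\sum\chi_Q\ell_Q$. Neighboring affine functions differ by at most $C\lambda s_Q^2$ on $2Q$, so $|D^2v_0|\le C\lamb da$ on $O$. The remaining bounds in \eqref{eq.cz} follow from \eqref{eq.e} and the choice of $\lambda$.

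5. \emph{Scales above $r$.} Let $\Xi$ be the maximum of $|4Q|^{-1}\sup_{\cW(4Q,I)}N$ over dyadic cubes with side in $[r,1/16]$. There are at most $CM^4$ of them. By \eqref{eq.scale} and (F3),
\[
\EE(\Xi-\Xi_0)_+\le1,\qquad\Xi_0:=\sup_{1\le m''\le m_1}k(m'')+C\sqrt{\log M}.
\]
If $s_Q\ge r$, then $v_Q*\varphi_r\in\cW(4Q,CI)$. If $s_Q<r$, then $v_Q*\varphi_r\in\cW(4Q',C|Q|r^{-4}I)$, where $Q'$ is the dyadic cube of side $r$ containing $Q$. In both cases $N(v_Q*\varphi_r)\le C|Q|\,\Xi$.

For the remaining part, the Cauchy--Schwarz inequality gives
\[
N(v_0*\varphi_r)\le C|N(1)|+\Theta\|D^2v_0\|_2,\qquad\Theta^2:=\sum_{j\ne0}\frac{|N(\mathbf e_j)|^2\,|\widehat\varphi(j/M)|^2}{(2\pi|j|)^4},
\]
and $\EE\Theta^2\le V+C$. The second hypothesis of the lemma ensures that $K-C\zeta_0-C_\theta\Xi_0\ge(1-\theta)K$. By \eqref{eq.cz}, the last term of \eqref{eq.macro} is therefore at most
\[
C_\theta+\EE\sup_{x\ge0}\Big\{\Theta\sqrt{\tfrac{32}3(1+C\theta)x}-(1-\theta)Kx\Big\}\le C_\theta+\frac{8(1+C\theta)(V+C)}{3(1-\theta)K}.
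\]
By \eqref{eq.V}, a small enough $\theta$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.low}]
Put $m=m_0M^4\Lambda^8$ and $N=N_m$. We may assume $k(m)\le K+1$, since otherwise there is nothing to prove. Fix a small $\theta>0$ depending on $\tau$, and $\chi\in C_c^\infty(Q_0)$ with $0\le\chi\le1$ and $\int\chi\ge1-\theta$. Define
\[
\Gamma=\sum_{0<|j|\le M}(2\pi|j|)^{-4}\mathbf e_j,\qquad\psi_0(x)=N(\Gamma(x-\cdot)),\qquad\psi=\beta\chi\psi_0 .
\]
We have $\Gamma(0)=\|D^2\Gamma\|_2^2=V$ and $\|\Gamma\|_2+\|\nabla\Gamma\|_2\le C$. Hence
\begin{equation}\label{eq.psi}
\EE N(\psi)=\beta V\!\int\!\chi,\qquad\EE\|D^2\psi\|_2^2\le\beta^2(\sqrt V+C_\theta)^2,\qquad\EE N(\psi)^2\le C\beta^2V^2\le C .
\end{equation}
The last bound follows by expanding $N(\psi)$ in $j$ and using fourth moments.

Divide $Q_0$ into cubes $Q$ of side $1/(M\Lambda)$ with centers $x_Q$. Let $\psi_0^Q$ and $\psi^Q$ be computed without the points in $Q$. For $i\le2$ we have $\|D^i\Gamma\|_2\le C\sqrt{\log M}$ and $\|D^i\Gamma\|_\infty\le CM^2$. Apply Bernstein's tail inequality and a union bound over the cubes and over a grid of mesh $c/M$, which controls the supremum of a trigonometric polynomial of degree $M$. With probability at least $1-M^{-2}$, for all $i\le2$ and all $Q$,
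\[
\|D^i\psi_0\|_\infty\le C\log M,\qquad|D^i(\psi_0-\psi_0^Q)(x_Q)|\le C\Lambda^{-2}\log M .
\]
Call this event $E$. On it, $\|D^3\psi_0\|_\infty\le CM\log M$, because $\psi_0$ has degree $M$. Since $\beta\log M\le1/C_\tau$, on $E$ we have
\begin{equation}\label{eq.good}
\|D^2\psi\|_\infty\le\theta,\qquad|D^2\psi(x)-D^2\psi^Q(x_Q)|\le1/\Lambda\quad(x\in Q).
\end{equation}

Put $A_Q=(1-1/\Lambda)I+D^2\psi^Q(x_Q)$ if this matrix lies between $I/2$ and $2I$, and $A_Q=I$ otherwise. It is independent of the points in $Q$. Pack all but a fraction $C/\Lambda$ of $Q$ with disjoint $A_Q$-cubes $D$ of volume $m_0/m=|Q|/\Lambda^4$. Let $w_1$ be the sum, over all $Q$ and $D$, of maximizers of $N$ on $\cW(D,A_Q)$. Conditioning on the points outside $Q$ and using \eqref{eq.scale} gives
\[
\EE N(w_1)\ge(1-C/\Lambda)K\,\EE\sum_Q|Q|\Phi(A_Q).
\]
On $E$, by \eqref{eq.good}, \eqref{eq.D} and \eqref{eq.e},
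\[
\sum_Q|Q|\Phi(A_Q)\ge1-\cD(\psi)-C/\Lambda\ge1-(1+C\theta)\tfrac3{32}\|D^2\psi\|_2^2-C/\Lambda .
\]

On $E$ we also have $\psi+w_1\in\cW(Q_0,I)$, by \eqref{eq.good}. Always $0\le N(w_1)\le2\sup_{\cW(Q_0,I)}N$, so (F3) and \eqref{eq.psi} give $\EE N(\psi+w_1)^2\le C(K+1)^2$. Therefore
\[
k(m)\ge\EE\big[N(\psi+w_1)1_E\big]\ge\EE N(\psi)+\EE N(w_1)-C(K+1)/M .
\]
Substituting \eqref{eq.psi} and \eqref{eq.V} proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.width}]
By (F5) we may work with a Poisson process of intensity $np$, at a cost of $O(n^{-1/2})=o(\eps)$. By Theorem \ref{thm.cell}, multiplying $nr^d$ by a bounded power of $\log n$ changes $k(nr^d)$ by a factor $1+o(1)$. Put
\[
G_r=G*\varphi_r,\qquad\fm(x)=\max\{1,\ r^{-d}\Delta G(x+4rQ_0)\},\qquad E=\{x\in\Omega:\fm(x)\le\Lambda\}.
\]
The integral of $\fm$ over a neighborhood of $\Omega$ is bounded, so $|\Omega\setminus E|\le C/\Lambda$.

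1. \emph{Construction of $G'$.} The function $G_r$ need not be within $\Lambda^2r^2$ of $G$ near a crease, so we keep only its tangent planes near $E$. For $x\in E$, (F1) shows that $\nabla G$ oscillates by at most $C\Lambda r$ on $x+3rQ_0$. Consequently $|D^2G_r|\le C\Lambda$ and $|D^3G_r|\le C\Lambda/r$ on $E^+:=E+rQ_0$.

For $y\in E^+$, the tangent plane $\ell_y$ of $G_r$ at $y$ satisfies, for all $x'\in\RR^d$,
\begin{align*}
\ell_y(x')&=\int\varphi_r(z)\big[G(y+z)+\langle\nabla G(y+z),x'-y\rangle\big]dz\\
&\le G(x')+\int\varphi_r(z)\langle\nabla G(y+z),z\rangle\,dz\ \le\ G(x')+C\Lambda r^2 .
\end{align*}
The last step uses $\int z\varphi_r(z)\,dz=0$. Define $G':=\max(G,\sup_{y\in E^+}\ell_y)$. Then $G\le G'\le G+C\Lambda r^2$ and $G'\in\cB(G)$. Since $G\le G_r$, we have $G'=G_r$ on the open set $E^+$. By \eqref{eq.small} and \eqref{eq.moll},
\begin{equation}\label{eq.reg}
\cA(G')\ge\int_E\Phi(D^2G_r)p^{1-2/d}\ge\cA(G_r)-o(1)\ge\cA(G)-o(1).
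\end{equation}

2. \emph{Part (a).} Write $g-G=\int\varphi_r(\cdot-x)(g-G)\,dx$ and take the supremum separately for each $x$. Extend $p$ by zero. By (F5) we may raise the intensity on $x+rQ_0$ to $np_+(x)$, where $p_+(x)$ is the supremum of $p$ on that cube. Apply Lemma \ref{lem.avg} to $G(x+r\,\cdot)/(r^2\fm(x))$, with $h=1/\Lambda$ and $m=np_+(x)r^d$. The expected supremum in (a) is then at most
\[
(1+o(1))\,\eps\int p_+^{1-2/d}\big[\Phi(D^2G_r)+C\Lambda^{-1/d}\fm\big]dx=\eps\big(\cA(G_r)+o(1)\big).
\]
Here we used (F1) and the convergence $p_+^{1-2/d}\to p^{1-2/d}$ in $L^{d/(d-1)}$. Now apply \eqref{eq.reg}.

3. \emph{Part (b).} Let $E'$ be the subset of $E$ on which $D^2G_r\succeq I/\Lambda$. On $E\setminus E'$ we have $\Phi(D^2G_r)\le\Lambda^{-1/d}(\Delta G_r)^{1-1/d}$, so this set contributes $o(1)$ to the integral in \eqref{eq.reg}.

Consider the grid cubes $Q\subset\Omega$ of side $r/\Lambda^3$ that contain a point $x_Q\in E'$. They cover $E'$ up to a set of volume $o(1)$. On such a cube $D^2G_r$ varies by at most $C\Lambda^{-2}$. Hence $A_Q:=(1-C/\Lambda)D^2G_r(x_Q)$ satisfies
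\[
A_Q\preceq D^2G'\preceq(1+C'/\Lambda)A_Q\quad\text{on }Q,
\]
and its condition number is at most $C\Lambda^2$.

Pack all but a fraction $C/\Lambda$ of $Q$ with disjoint $A_Q$-cubes $D$ of volume $(r/\Lambda^5)^d$. In $Q$, split off an independent Poisson subprocess of intensity $n\min_Qp$. In each $D$, choose a maximizer over $\cW(D,A_Q)$ for this subprocess; the other points contribute mean zero. Let $w$ be the sum of these maximizers.

Then $G'+w$ is convex and $|w|\le C\Lambda r^2$. Since $w$ has compact support, the limiting slopes along each coordinate line are unchanged, so $\|\nabla(G'+w)\|_\infty\le\|\nabla G'\|_\infty$. Thus $G'+w\in\cB(G)$ for large $n$. The deterministic function $G'-G$ contributes mean zero. By \eqref{eq.scale}, \eqref{eq.small} and \eqref{eq.reg},
\[
\EE S_n(G'+w-G)=(1+o(1))\,\eps\sum_Q|Q|\,\Phi(A_Q)\Big(\min_Qp\Big)^{1-2/d}\ge\eps\big(\cA(G)-o(1)\big).\qedhere
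\]
\end{proof}

\end{document}
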